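\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}

\title{Local integrability of Bessel distributions on $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a connected reductive group over a non-Archimedean local field. We prove that every Bessel distribution of an irreducible smooth representation of $G$ is given by a function which is locally in $L^t$, for an explicit $t>1$. The proof gives a power saving for the Kloosterman integrals of the long Weyl element. For split groups the saving is uniform in the prime.
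\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a non-Archimedean local field, of any characteristic, and let $G$ be the group of $F$-rational points of a connected reductive group over $F$. Let $P=MU$ be a minimal parabolic subgroup, assumed to be proper, and let $\psi$ be a non-degenerate character of $U$. In this article we prove that the Bessel distributions on $G$ are locally integrable functions.

Let $\pi$ be an irreducible smooth representation of $G$, and choose Whittaker functionals $\ell\in\Hom_U(\pi,\psi)$ and $\ell^\vee\in\Hom_U(\pi^\vee,\psi^{-1})$. For $f\in C_c^\infty(G)$, the functional
$$v^\vee\mapsto\int_Gf(g)\,\ell^\vee(\pi^\vee(g^{-1})v^\vee)\,dg$$
is smooth. It is therefore a vector of $\pi$, which we write as $\pi(f)\ell^\vee$. The associated \emph{Bessel distribution} is
$$B(f)=\ell(\pi(f)\ell^\vee).$$
These distributions take the place of characters in the Kuznetsov trace formula. The \emph{regularity problem} asks whether they satisfy the analogue of Harish-Chandra's theorem: is $B$ given by integration against a locally integrable function?

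The place of orbital integrals is taken by \emph{Kloosterman integrals}. Let $w_0$ be the long Weyl element and let $\Omega=UMw_0U$ be the open cell. For $\varphi\in C_c^\infty(G)$ and $g\in\Omega$, put
$$J(g,\varphi)=\int_U\int_U\varphi(ugu')\,\psi(uu')^{-1}\,du\,du'.$$
Let $\delta$ be the modulus character of $P$, and set $D(umw_0u')=\delta(m)^{-1/2}$. For ${\rm SL}_n$, this is the absolute value of the product of the lower left minors. Taking absolute values in $J$ gives the trivial bound $D^{-1-\eps}$ (see \cite{DR} for split groups), which just fails to be locally integrable.

For quasi-split groups, Baruch showed that the restriction of $B$ to $\Omega$ is a locally constant function \cite{Ba2}. He solved the regularity problem for ${\rm GL}_2$ and ${\rm GL}_3$ \cite{Ba1,Ba3}. Bessel functions are locally Kloosterman integrals, by Baruch \cite{Ba4} for ${\rm GL}_n$ and by Lapid and Mao \cite{LM1} for split groups. Miao studied local integrability for ${\rm GL}_n$ by estimating Kloosterman sums \cite{Mi}. For split $p$-adic groups, Cai, Chai and Liu reduced regularity to non-trivial bounds for the Kloosterman sums of all Levi subgroups \cite{CCL}. Such bounds are known for ${\rm GL}_3$ \cite{St}, for ${\rm Sp}_4$ \cite{Ma}, and for ${\rm GL}_n$ \cite{BM,Li}. To our knowledge, both the bounds and the regularity problem have remained open for general split groups.

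Write the sum of the positive roots, counted with multiplicity, as $2\rho=\sum_\alpha d_\alpha\alpha$, where $\alpha$ runs over the simple roots. Let $d$ be the largest $d_\alpha$. Put $\kappa=1/2$ if ${\rm char}\,F\neq2$, and $\kappa=1/4$ otherwise. Our main result is the following.

\begin{theorem}\label{intro}
Let $B$ be a Bessel distribution of an irreducible smooth representation of $G$. There is a locally constant function $j$ on $\Omega$ such that
$$B(f)=\int_\Omega f(g)j(g)\,dg\quad\text{for all } f\in C_c^\infty(G).$$
On each compact subset of $G$ we have $|j|\ll_\eps D^{-1+\kappa/d-\eps}$, for every $\eps>0$. In particular, $j$ is locally in $L^t$ on $G$ whenever $1\leq t<d/(d-\kappa)$.
\end{theorem}

The same bound holds for all the integrals $J(g,\varphi)$. For the long element Kloosterman sums of any Chevalley group, we obtain the saving $1/(2d)$ uniformly in the prime. Theorem \ref{main} collects these statements. For ${\rm GL}_n$ we have $d=\lfloor n^2/4\rfloor$, so the saving has the same order as in \cite{BM,Li}. Those papers also treat other Weyl elements, which we do not. Nor do we determine the best range of $t$. In the appendix we show that no $t>1$ works for all groups.

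Our Mackey argument resembles one in Nadimpalli's classification of the generic cuspidal representations of $U(2,1)$ \cite{Na}, which builds on Blondel and Stevens \cite{BS}. There, the inducing data give a function $\psi_\beta$, and a variety $\mathfrak X_\beta$ of Borel subgroups on whose unipotent radicals $\psi_\beta$ is a character. A term of the Mackey decomposition is discarded when a valuation estimate produces a small unipotent subgroup on which two characters disagree. In our argument, the role of the cuspidal type is played by a large compact subgroup of $U$, carrying the character $\psi$. For split groups this corresponds to a regular nilpotent $\beta$, and the Bruhat cells that survive are those which can meet $\mathfrak X_\beta$.

The argument is used twice. One use reduces $B$, on any compact set, to a Kloosterman integral. The other gives an inequality between valuations, which shows that few points in the domain of that integral have all their simple root coordinates small. At the remaining points the integrand oscillates along a torus.

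Several ideas are borrowed. The induction over Bruhat cells goes back to \cite{CS,JY,Ba4,CST}. Averaging a Kloosterman sum over a torus is due to G.~Stevens \cite{St}. Proposition \ref{rare} is an explicit form of the convergence results in \cite[\S6.3]{SV} and \cite[Lemma B.3.1]{BP}.

Section \ref{prelims} fixes notation, and Section \ref{mackey} contains the Mackey argument. The valuation estimate is proved in Section \ref{valuations} and applied to Kloosterman integrals in Section \ref{kloosterman}. Section \ref{bessel} expresses $B$ through a Whittaker function, and Section \ref{final} completes the proof.

\section{Preliminaries}\label{prelims}

All representations are complex. We write $X\ll Y$ if $|X|\leq cY$ for a constant $c$, and $X\asymp Y$ if $X\ll Y\ll X$. Except in \ref{split}, the constants may depend on $F$, $G$, $\psi$, $\eps$, and on the compact sets and test functions that have been fixed.

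\subsection{}
Let $\oo$, $\pp$, $\varpi$ and $q$ be the ring of integers of $F$, its maximal ideal, a uniformizer and the cardinality of the residue field. We give $\oo$ volume one. Fix a character $\psi_F$ of $F$ which is trivial on $\oo$ but not on $\pp^{-1}$. For an open subgroup $H$ of $\oo^\times$, put
$$k_H(x,y)=\vol(H)^{-1}\int_H\psi_F(-xh-yh^{-1})\,dh.$$

\begin{lemma}\label{classical}
We have $k_H(x,y)\ll_H\max(1,|y|)^{-\kappa}$, uniformly in $x,y\in F$.
\end{lemma}
\begin{proof}
We may assume that $|y|=q^l$ with $l$ large. Put $i=\lceil l/2\rceil$. For $z\in\pp^i$, replacing $h$ by $h(1+z)$ multiplies the integrand by $\psi_F(-(xh-yh^{-1})z)$. Hence only those $h$ with $xh^2/y\in1+\pp^{l-i}$ contribute. The ratio of two such elements has its square in $1+\pp^{l-i}$. So they form a set of measure $\ll q^{-2\kappa(l-i)}\ll q^{-\kappa l}$.
\end{proof}

\subsection{}
Let $S$ be the maximal split torus centralised by $M$; the quotient $M/S$ is compact. Let $\bar P$ be the parabolic subgroup opposite to $P$, and let $\Delta$ be the set of simple roots. Elements of the Weyl group are identified with fixed representatives in $G$. We put $\alpha^*=-w_0\alpha$. For a root $\alpha$, the function $|\alpha|$ on $S$ extends uniquely to a positive character of $M$.

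The root group $U_\alpha$ is understood to contain $U_{2\alpha}$. The quotient $U_\alpha/U_{2\alpha}$ is an $F$-vector space, on which $M$ acts linearly and $S$ acts through $\alpha$. The non-degeneracy of $\psi$ means that
$$\psi(u)=\psi_F\Big(\sum_{\alpha\in\Delta}\chi_\alpha(u)\Big),$$
where $\chi_\alpha$ is the projection of $U$ onto $U_\alpha/U_{2\alpha}$ followed by a non-zero linear form.

Let $G_\ad$ be the group of $F$-points of the adjoint group. It acts on $G$ by conjugation, written $g\mapsto{}^sg$, and on the Lie algebra $\mathfrak g$ of $G$. We identify $U$ with its image in $G_\ad$. The simple roots identify the corresponding maximal split torus $S_\ad$ of $G_\ad$ with $(F^\times)^\Delta$. For $s\in S_\ad$ we have
$$\chi_\alpha({}^su)=\alpha(s)\chi_\alpha(u),\qquad\delta(s)=\prod_\alpha|\alpha(s)|^{d_\alpha}.$$

Fix compact open subgroups $U_1\subset U_2\subset\cdots$ of $U$, with union $U$, which are stable under $S_\ad(\oo)=(\oo^\times)^\Delta$. In any smooth representation of $U$, let $e_n$ be the projector
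$$e_nv=\vol(U_n)^{-1}\int_{U_n}\psi(u)^{-1}\,uv\,du.$$
Then $e_{n'}e_n=e_{n'}$ for $n'\geq n$. A vector $v$ maps to zero in the space of $(U,\psi)$-coinvariants if and only if $e_nv=0$ for large $n$.

\subsection{}\label{heights}
Fix a lattice $\mathcal L$ in $\mathfrak g$ which is the sum of its intersections with the weight spaces of $S$. It defines a norm on $\bigwedge^{\dim U}\mathfrak g$, with non-zero values in $q^{\mathbb Z}$. Let $\xi$ span the top exterior power of the Lie algebra of $U$, and put
$$\eta(g)=\|\Ad(g^{-1})\xi\|.$$
This function is defined on both $G$ and $G_\ad$, and it satisfies $\eta(umg)=\delta(m)^{-1}\eta(g)$. The convergence of the standard intertwining integral \cite[\S3]{Ca} says that
\begin{equation}\label{GK}
\int_U\eta(w_0u)^{-t}\,du<\infty\quad\text{for } t>1/2.
\end{equation}
Consequently the sets $U(Y)=\{u\in U:\eta(w_0u)=Y\}$ satisfy
\begin{equation}\label{trivial}
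\vol U(Y)\ll Y^{1/2+\eps}.
\end{equation}
If $C\subset G$ is compact, then $\eta\asymp1$ on $UC$. Therefore
\begin{equation}\label{support}
mw_0u\in UC\quad\Longrightarrow\quad\eta(w_0u)\asymp D(mw_0)^{-2}.
\end{equation}
We also note that $\vol\{u\in U:uh\in C\}\leq\vol(U\cap CC^{-1})$, for every $h\in G$.

\begin{lemma}\label{integrable}
For $t<1$, the function $D^{-t}$ is locally integrable on $G$.
\end{lemma}
\begin{proof}
The complement of $\Omega$ has measure zero. In the coordinates $g=u'mw_0u$, the Haar measure is $D(mw_0)^2\,du'\,dm\,du$. Let $C$ be compact, and fix $u$. Since $P\backslash G$ is compact, the elements $m$ with $mw_0u\in UC$ lie in a translate of a compact set which is independent of $u$. By \eqref{support}, we get
$$\int_CD^{-t}\,dg\ll\int_U\eta(w_0u)^{t/2-1}\,du,$$
and this is finite by \eqref{GK}.
\end{proof}

For $g\in\Omega$, the double coset $UgU$ is closed in $G$ and homeomorphic to $U\times U$. So the integrand in $J(g,\varphi)$ has compact support, and $J(\cdot,\varphi)$ is locally constant on $\Omega$. We shall also use the truncated integrals
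$$J_n(g,\varphi)=\int_U\int_{U_n}\varphi(ugu')\,\psi(uu')^{-1}\,du'\,du,$$
which are locally constant on all of $G$.

\section{Mackey decomposition along Bruhat cells}\label{mackey}

\subsection{}
Let $\theta$ be either the trivial character of $U$ or $\psi$. Let $\mathcal C_\theta$ be the space of functions $\Phi$ on $G$ which satisfy $\Phi(ug)=\theta(u)\Phi(g)$ and are right invariant under some open subgroup. The group $G$ acts on it by right translation. List the Weyl group as $w_1,\dots,w_k$ in order of non-decreasing length, so that $w_k=w_0$. The sets $Z_i=\bigcup_{i'\leq i}Pw_{i'}U$ are closed, and we put $Z_0=\emptyset$.

\begin{lemma}\label{cell}
Let $K$ be a compact open subgroup of $G$, and let $w=w_i$. There are an integer $n$ and an open subgroup $K'\subset K$, depending only on $K$ and $i$, with the following properties. The character $\psi$ is non-trivial on $U_n\cap U_\alpha$ for all $\alpha\in\Delta$. If $\Phi\in\mathcal C_\theta$ is $K$-invariant and vanishes on $Z_{i-1}$, then $\Psi=e_n\Phi$ is $K'$-invariant and vanishes on $Z_{i-1}$. On the cell $PwU$, the function $\Psi$ is supported in $UM_\Psi wU_n$, where $M_\Psi=\{m\in M:\Psi(mw)\neq0\}$. Every $m\in M_\Psi$ satisfies
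\begin{equation}\label{agree}
\theta(mwuw^{-1}m^{-1})=\psi(u)\quad\text{for all } u\in U_n\cap w^{-1}Uw.
\end{equation}
\end{lemma}
\begin{proof}
The function $\Phi$ vanishes on the open set $Z_{i-1}K$. The complement of this set in $Z_i$ is compact modulo $P$ and lies in $PwU$. Hence it lies in $PwU_n$ for large $n$. Both $Z_{i-1}$ and $PwU_n$ are right $U_n$-stable. So $\Psi$ vanishes on $Z_{i-1}$, and on the cell it is supported in $PwU_n$. It is invariant under $K'=\bigcap_{u\in U_n}uKu^{-1}$.

We have $\Psi(u'mwu)=\theta(u')\Psi(mw)\psi(u)$ for $u'\in U$ and $u\in U_n$. This gives the support. If $u$ also lies in $w^{-1}Uw$, we can move it to the left of $mw$, and we obtain \eqref{agree}.
\end{proof}

\subsection{The case where $\theta$ is trivial}
Here only the open cell survives. We recover a result of Casselman and Shalika \cite[\S2]{CS}, in the uniform form that we need.

\begin{proposition}\label{stable}
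For each compact open subgroup $K$ there is an integer $n$ with the following property. For all $K$-invariant $\Phi\in\mathcal C_1$ and all $n'\geq n$,
$$\int_{U_{n'}}\Phi(w_0u)\psi(u)^{-1}\,du=\int_{U_n}\Phi(w_0u)\psi(u)^{-1}\,du.$$
\end{proposition}
\begin{proof}
If $w_i\neq w_0$, then $w_i\alpha>0$ for some $\alpha\in\Delta$, and \eqref{agree} fails on $U_n\cap U_\alpha$. So the function $\Psi$ of Lemma \ref{cell} vanishes on $Z_i$.

Apply the lemma successively for $i=1,\dots,k-1$. We obtain a function $\Phi'$ which vanishes on $Z_{k-1}$ and is invariant under an open subgroup depending only on $K$. It is therefore supported in $Pw_0U_n$, for some $n$ depending only on $K$. Take $n$ larger than all the indices used. Then $e_{n'}\Phi=e_{n'}\Phi'$ for $n'\geq n$, and $\vol(U_{n'})(e_{n'}\Phi')(w_0)$ does not depend on $n'$.
\end{proof}

\subsection{The case where $\theta=\psi$}
More cells survive in this case. We show that only a compact part of each of them matters on a given compact set.

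For $\alpha\in\Delta$, let $\mathfrak n_\alpha$ be the sum of the root spaces of the positive roots involving $\alpha$. Let $\xi_\alpha$ span its top exterior power, inside $\bigwedge^{\dim\mathfrak n_\alpha}\mathfrak g$. The group $U$ fixes $\xi_\alpha$, and $M$ scales it by a character of absolute value
$$\delta_\alpha=\prod_{\gamma\in\Delta}|\gamma|^{c_{\alpha\gamma}},\qquad c_{\alpha\gamma}\geq0,\quad c_{\alpha\alpha}>0.$$
The vector $\Ad(w_0^{-1})\xi_\alpha$ spans a weight space, and its weight is minimal among the weights of this exterior power. Let $D_\alpha(g)$ be the absolute value of the coefficient of this vector in $\Ad(g^{-1})\xi_\alpha$. Then $D_\alpha$ is continuous, and
$$D_\alpha(umgu')=\delta_\alpha(m)^{-1}D_\alpha(g)\quad\text{for } u,u'\in U,\ m\in M.$$

\begin{lemma}\label{compact}
Take $\theta=\psi$ in Lemma \ref{cell}, and let $C\subset G$ be compact. If $K'$ is small enough, then the set of $m\in M_\Psi$ such that $mwU_nK'$ meets $UCU$ is relatively compact.
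\end{lemma}
\begin{proof}
We may assume that $M_\Psi$ is non-empty. Let $m\in M_\Psi$. For $u\in U\cap wK'w^{-1}$ we have $\Psi(mw)=\Psi(muw)=\psi(mum^{-1})\Psi(mw)$. So each linear form $\chi_\alpha\circ\Ad(m)$ stays in a compact set. Since $M/S$ is compact, we get
\begin{equation}\label{upper}
|\alpha|(m)\ll1\quad\text{for all }\alpha\in\Delta.
\end{equation}

Let $I=\{\alpha\in\Delta:w\alpha>0\}$, and take $\alpha\in I$. Apply \eqref{agree} to $U_n\cap U_\alpha$. Since $\psi$ is trivial on $U_{w\alpha}$ unless $w\alpha$ is simple, we find that $w\alpha\in\Delta$. Moreover, the form $\chi_{w\alpha}\circ\Ad(mw)$ lies in the coset of $\chi_\alpha$ modulo the annihilator of $U_n\cap U_\alpha$. This coset is compact and does not contain zero. Thus $|\alpha|(m)\asymp1$ for all $\alpha$ in the subset $I'=wI$ of $\Delta$.

Let $w_I$ be the long element of the Weyl group generated by $I$. The element $ww_I$ makes every root in $I$ negative. For $\alpha\in\Delta\setminus I$, the root $ww_I\alpha$ is congruent to $w\alpha$ modulo the span of $I'$. As $w\alpha$ is negative and lies outside that span, $ww_I\alpha$ is negative too. Hence $w=w_0w_I=w_{I'}w_0$.

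Now let $\alpha\in\Delta\setminus I'$. Since $w_{I'}$ normalises $\mathfrak n_\alpha$, we have $D_\alpha(w)\neq0$. For small $K'$, the function $D_\alpha$ is therefore bounded below on $wU_nK'$. It is bounded above on $UCU$. If $mwU_nK'$ meets $UCU$, it follows that $\delta_\alpha(m)\gg1$, and then $|\alpha|(m)\gg1$ by \eqref{upper}.

So $|\alpha|(m)\asymp1$ for all $\alpha\in\Delta$. We also have $|\chi(m)|\asymp1$ for each rational character $\chi$ of $G$, because $\chi$ is trivial on $U$. These conditions confine $m$ to a compact set.
\end{proof}

\begin{proposition}\label{localise}
Let $\Phi\in\mathcal C_\psi$, and let $C\subset G$ be compact. There is a function $\varphi\in C_c^\infty(G)$ such that, for all large $n$ and all $g\in C$,
$$\int_{U_n}\Phi(gu)\psi(u)^{-1}\,du=J_n(g,\varphi).$$
\end{proposition}
\begin{proof}
Put $\Phi_0=\Phi$, and suppose that $\Phi_{i-1}\in\mathcal C_\psi$ vanishes on $Z_{i-1}$. Let $\Psi=e_{n_i}\Phi_{i-1}$ and $K'$ be given by Lemmas \ref{cell} and \ref{compact}. Let $\Psi_i$ be the product of $\Psi$ with the characteristic function of $Pw_iU_{n_i}K'$. Then $\Phi_i=\Psi-\Psi_i$ lies in $\mathcal C_\psi$ and vanishes on $Z_i$. At the last step we get $\Phi_k=0$. Hence $e_n\Phi=\sum_ie_n\Psi_i$ for large $n$.

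The function $\Psi_i$ is supported in $UM_\Psi w_iU_{n_i}K'$. By Lemma \ref{compact}, there is a compact open set $C_i$ such that $\Psi_i$ agrees on $UCU$ with $\Psi_i{\bf 1}_{UC_i}$. The function $\sum_i\Psi_i{\bf 1}_{UC_i}$ has compact support modulo $U$. It is therefore of the form $g\mapsto\int_U\varphi(ug)\psi(u)^{-1}du$, with $\varphi\in C_c^\infty(G)$. Since $CU_n\subset UCU$, this $\varphi$ has the required property.
\end{proof}

\section{Estimating the simple root coordinates}\label{valuations}

\subsection{}
For $y=(y_\alpha)\in\oo^\Delta$ with non-zero entries, put
$$c(y,Y)=\int_{U(Y)}\psi_F\Big(-\sum_\alpha y_\alpha\chi_\alpha(u)\Big)\,du.$$
The basic inequality says that this integral vanishes unless the valuations of the $y_\alpha$ are large in terms of $Y$.

\begin{lemma}\label{basic}
If $c(y,Y)\neq0$, then $\prod_\alpha|y_\alpha|^{d_\alpha}\ll Y^{-1/2}$.
\end{lemma}
\begin{proof}
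We work in $G_\ad$. Let $a\in S_\ad$ be given by $\alpha(a)=y_\alpha$, and let $\Phi_a\in\mathcal C_1$ be the characteristic function of the set $\{g:\eta(ga)=Y\delta(a)\}$. We have $\eta(w_0a^{-1}ua)=\delta(a)^{-1}\eta(w_0ua)$. So the substitution $u\mapsto a^{-1}ua$ gives
\begin{equation}\label{jacquet}
c(y,Y)=\delta(a)^{-1}\int_U\Phi_a(w_0u)\psi(u)^{-1}\,du.
\end{equation}

Fix a compact open subgroup $K=(K\cap U)(K\cap\bar P)$ which stabilises $\mathcal L$ and is such that $\psi$ is trivial on $K\cap U$. Let $b\in K\cap\bar P$. Passing from $\Ad(b)$ to $\Ad(a^{-1}ba)$ multiplies each block, with respect to the weight spaces, by a product of non-negative powers of the $y_\alpha$. Hence $a^{-1}ba$ also stabilises $\mathcal L$, and $\Phi_a$ is right invariant under $K\cap\bar P$.

It follows that the average of $\Phi_a$ over $K\cap U$ is $K$-invariant. Replacing $\Phi_a$ by this average does not change the integral in \eqref{jacquet}, nor its truncation to any $U_n$ containing $K\cap U$. By Proposition \ref{stable}, the integral may therefore be taken over $U_n$, with $n$ \emph{independent of $a$ and $Y$}.

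If it is non-zero, then $\eta(w_0ua)=Y\delta(a)$ for some $u\in U_n$. The operator $\Ad(a^{-1})$ has norm $\delta(a)^{-1}$ on $\bigwedge^{\dim U}\mathfrak g$. So $Y\delta(a)\ll\delta(a)^{-1}$, which is the assertion.
\end{proof}

\subsection{}
For $z=(z_\alpha)\in F^\Delta$, put
$$E(z,Y)=\int_{U(Y)}\prod_\alpha\max(1,|\chi_\alpha(u)-z_\alpha|)^{-\kappa}\,du.$$

\begin{proposition}\label{rare}
Uniformly in $z$ and $Y$, we have $E(z,Y)\ll Y^{(1-\kappa/d)/2+\eps}$.
\end{proposition}
\begin{proof}
On $\oo\setminus\{0\}$ we can write $|y|^{\kappa-1}=\sum_{l\geq0}b_l{\bf 1}_{\pp^l}(y)$, with $b_l\geq(1-q^{\kappa-1})q^{(1-\kappa)l}$. The Fourier transform of ${\bf 1}_{\pp^l}$ is $q^{-l}{\bf 1}_{\pp^{-l}}$. Hence
$$\int_\oo\psi_F(-xy)\,|y|^{\kappa-1}\,dy\geq(1-q^{\kappa-1})\max(1,|x|)^{-\kappa}.$$
We insert this for each $\alpha$ and change the order of integration. The shift $z$ contributes only a factor of absolute value one, so
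\begin{equation}\label{fourier}
E(z,Y)\leq(1-q^{\kappa-1})^{-|\Delta|}\int_{\oo^\Delta}|c(y,Y)|\prod_\alpha|y_\alpha|^{\kappa-1}\,dy.
\end{equation}
By Lemma \ref{basic}, the integrand vanishes unless $\prod_\alpha|y_\alpha|\ll Y^{-1/(2d)}$. By \eqref{trivial}, we have $c(y,Y)\ll Y^{1/2+\eps}$. For $0<\eps<\kappa$, the integral is therefore
$$\ll Y^{1/2+\eps}\,Y^{-(\kappa-\eps)/(2d)}\int_{\oo^\Delta}\prod_\alpha|y_\alpha|^{\eps-1}\,dy.$$
The last integral converges, and the result follows on renaming $\eps$.
\end{proof}

\section{Kloosterman integrals}\label{kloosterman}

\subsection{The general case}
For $s\in S_\ad(\oo)$, put
$$s'=w_0^{-1}sw_0,\qquad x_s=({}^sw_0)^{-1}w_0\in G,\qquad\tau_s(g)={}^sg\,x_s.$$
The image of $x_s$ in $G_\ad$ is $ss'^{-1}$, and $s$ acts trivially on $M$. Hence
\begin{equation}\label{twist}
\tau_s(mw_0)=mw_0,\qquad\tau_s(ugu')={}^su\;\tau_s(g)\;{}^{s'}u',\qquad\alpha^*(s')=\alpha(s)^{-1}.
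\end{equation}
The map $\tau_s$ preserves the Haar measure of $G$. Any given function in $C_c^\infty(G)$ is invariant under $\tau_s$ for all $s$ close to $1$.

\begin{proposition}\label{bound}
Let $\varphi\in C_c^\infty(G)$. Then $J(g,\varphi)\ll D(g)^{-1+\kappa/d-\eps}$ for $g\in\Omega$. Moreover, for every $f\in C_c^\infty(G)$,
$$\lim_{n\to\infty}\int_Gf(g)J_n(g,\varphi)\,dg=\int_\Omega f(g)J(g,\varphi)\,dg.$$
\end{proposition}
\begin{proof}
We may assume that $\eps<\kappa/d$. Choose an open subgroup $H\subset\oo^\times$ such that $f$ and $\varphi$ are invariant under $\tau_s$ for all $s\in H^\Delta$. For the first assertion, take $f=0$. Let $\tilde J_n(g)$ and $\tilde J(g)$ be the averages of $J_n(\tau_s(g),\varphi)$ and $J(\tau_s(g),\varphi)$ over $s\in H^\Delta$. By \eqref{twist} and the stability of $U_n$ under $S_\ad(\oo)$,
$$\tilde J_n(g)=\int_U\int_{U_n}\varphi(ugu')\prod_\alpha k_H\big(\chi_\alpha(u),\chi_{\alpha^*}(u')\big)\,du'\,du.$$
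For $g\in\Omega$, the same formula with $U$ in place of $U_n$ gives $\tilde J(g)$. In particular, $\tilde J_n(g)\to\tilde J(g)$.

Write $g=u_1mw_0u_2$, and let $C$ be the support of $\varphi$. We apply Lemma \ref{classical}, integrate over $u$, and substitute $u''=u_2u'$. This gives
$$\tilde J_n(g)\ll\int_U{\bf 1}_{UC}(mw_0u'')\prod_\alpha\max(1,|\chi_\alpha(u'')-\chi_\alpha(u_2)|)^{-\kappa}\,du''.$$
By \eqref{support}, the element $u''$ lies in one of boundedly many sets $U(Y)$, each with $Y\asymp D(g)^{-2}$. Proposition \ref{rare} now gives
\begin{equation}\label{dominate}
\tilde J_n(g)\ll D(g)^{-1+\kappa/d-\eps},
\end{equation}
uniformly in $n$ and in $g\in\Omega$. The same bound holds for $\tilde J$. We have $\tilde J(mw_0)=J(mw_0,\varphi)$, and both $|J(\cdot,\varphi)|$ and $D$ are invariant under $U\times U$. This proves the first assertion.

By Lemma \ref{integrable}, the right side of \eqref{dominate} is locally integrable. Using the invariance of $f$ and dominated convergence, we get
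$$\int fJ_n=\int f\tilde J_n\longrightarrow\int f\tilde J=\int fJ.\qedhere$$
\end{proof}

\subsection{The split case}\label{split}
Let $G$ come from a Chevalley group over $\mathbb Z$, of rank $r$ and with $N$ positive roots. Take $F=\mathbb Q_p$, and let $K$ be the group of $\mathbb Z_p$-points. We choose $w_0\in K$ and $\vol(U\cap K)=1$, and we take $\mathcal L=\mathfrak g(\mathbb Z_p)$ and $\|\xi\|=1$. Let $\psi$ and $\psi'$ be non-degenerate characters whose forms $\chi_\alpha$ are unit multiples of the root coordinates. The local Kloosterman sum is
$$\Kl_p(m)=\int_U\int_U{\bf 1}_K(umw_0u')\,\psi(u)^{-1}\psi'(u')^{-1}\,du\,du'.$$
It vanishes unless $D(mw_0)=p^{-L}$ for an integer $L\geq0$.

\begin{proposition}\label{uniform}
We have $\Kl_p(m)\ll(1+L)^{N+r}p^{L(1-1/(2d))}$, with a constant depending only on the root system.
\end{proposition}
\begin{proof}
The function ${\bf 1}_K$ is invariant under all the maps $\tau_s$, so we may average with $H=\mathbb Z_p^\times$. For this $H$ the constant in Lemma \ref{classical} is absolute. For odd $p$ this follows from the bounds of Weil and Sali\'e \cite[Chapters 11 and 12]{IK}, and for $p=2$ from the lemma itself. If $umw_0u'\in K$, then $u'\in U(p^{2L})$, and $u$ is determined modulo $U\cap K$. So \eqref{fourier} gives
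\begin{equation}\label{first}
\Kl_p(m)\ll\int_{\mathbb Z_p^r}|c(y,p^{2L})|\prod_\alpha|y_\alpha|^{-1/2}\,dy.
\end{equation}

Let $\lambda$ be the dominant coweight such that $\langle\alpha,\lambda\rangle$ is the valuation of $y_\alpha$, and put $|\lambda|=\sum_\alpha\langle\alpha,\lambda\rangle$. Let $n_\lambda(\mu)$ be the multiplicity of the weight $\mu$ in the irreducible representation of the dual Lie algebra with highest weight $\lambda$. We apply the Casselman--Shalika formula \cite[Theorem 5.4]{CS} to $G_\ad$ and to the powers of $\delta$. After the substitution used in \eqref{jacquet}, it reads
$$\sum_{L\geq0}p^{-L}c(y,p^{2L})X^L=\prod_{\gamma>0}\big(1-p^{-1}X^{\langle\rho,\gamma^\vee\rangle}\big)\sum_\mu n_\lambda(\mu)X^{\langle\rho,\lambda-\mu\rangle}.$$

We bound the exponents on the right. First, $\langle\rho,\lambda-\mu\rangle\leq\langle2\rho,\lambda\rangle\leq d|\lambda|$. Next, consider an irreducible component of rank $r'$ and Coxeter number $h$. The sum of its $d_\alpha$ is at least the number $r'h/2$ of its positive roots. Hence its roots satisfy $\langle\rho,\gamma^\vee\rangle<h\leq2d$.

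A contribution to the coefficient of $X^L$ which uses $i$ factors $p^{-1}$ therefore satisfies $L\leq2di+d|\lambda|$. By the Poincar\'e--Birkhoff--Witt theorem, at most $(1+L)^N$ weights, counted with multiplicity, have $\langle\rho,\lambda-\mu\rangle\leq L$. Thus
$$p^{-|\lambda|/2}|c(y,p^{2L})|\leq2^N(1+L)^N\,p^{L}\min\big(p^{-L/(2d)},\,p^{-|\lambda|/2}\big).$$
The elements $y$ with a given $\lambda$ form a set of measure at most $p^{-|\lambda|}$, on which $\prod_\alpha|y_\alpha|^{-1/2}=p^{|\lambda|/2}$. Finally, the sum over $\lambda$ of the minimum above is $\ll(1+L)^rp^{-L/(2d)}$. Substituting in \eqref{first} proves the proposition.
\end{proof}

\section{Bessel distributions}\label{bessel}

\subsection{}
Let $V$ be a smooth representation of $G$. For $v\in V$ and $v^\vee\in V^\vee$, put
$$b_n(v,v^\vee)=\int_{U_n}\langle uv,v^\vee\rangle\,\psi(u)^{-1}\,du=\vol(U_n)\langle e_nv,v^\vee\rangle.$$
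For quasi-split $p$-adic groups, the next lemma is in \cite[\S2]{LM2}. We give a proof that applies to every $G$.

\begin{lemma}\label{pairing}
Let $\pi$ be irreducible. For $v\in\pi$ and $v^\vee\in\pi^\vee$, the sequence $b_n(v,v^\vee)$ is eventually constant. Denote its limit by $b(v,v^\vee)$. Every element of $\Hom_U(\pi^\vee,\psi^{-1})$ is of the form $b(v,\cdot)$, for some $v\in\pi$.
\end{lemma}
\begin{proof}
Embed $\pi$ in $V=\Ind_Q^G\sigma$, where $Q\supset P$ is a parabolic subgroup and $\sigma$ is an irreducible cuspidal representation of its Levi quotient. Let $V_0\subset V$ and $V_0^\vee\subset V^\vee$ be the spaces of functions supported in the open double coset $Qw_0U$.

For any other double coset $QwU$, there is an $\alpha\in\Delta$ such that $wU_\alpha w^{-1}$ lies in the unipotent radical of $Q$. Such a coset contributes nothing to the $(U,\psi)$-coinvariants. So every vector of $V$ is the sum of a vector of $V_0$ and a vector killed by $e_n$ for large $n$. The same holds for $V^\vee$, with $\psi^{-1}$ in place of $\psi$.

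Put $U'=U\cap w_0^{-1}Qw_0$. For $v\in V_0$ and $v^\vee\in V_0^\vee$, we have
$$\langle uv,v^\vee\rangle=\int_{U'\backslash U}\langle v(w_0xu),v^\vee(w_0x)\rangle\,dx.$$
The functions $x\mapsto v(w_0x)$ and $x\mapsto v^\vee(w_0x)$ have compact support modulo $U'$. The matrix coefficients of $\sigma$ have compact support on $w_0U'w_0^{-1}$. Hence $\langle uv,v^\vee\rangle$ has compact support in $u$. It follows that $b_n$ is eventually constant for every pair of vectors in $V\times V^\vee$.

An unramified twist of $\sigma$ is unitary. This gives a $U$-invariant inner product on $V_0$, and the inner product with a vector $v\in V_0$ is given by some $v^\vee\in V_0^\vee$. For this pair,
$$b(v,v^\vee)=\vol(U_n)\|e_nv\|^2\quad\text{for large } n.$$
So $b(v,\cdot)\neq0$ whenever $v\in V$ has non-zero image in $V_{U,\psi}$.

Now $\pi^\vee$ is a quotient of $V^\vee$, and taking coinvariants is exact. Thus $b$ defines a pairing between $\pi_{U,\psi}$ and $(\pi^\vee)_{U,\psi^{-1}}$ with trivial left kernel. Exchanging the roles of $(\pi,\psi)$ and $(\pi^\vee,\psi^{-1})$ shows that the right kernel is trivial too. Both spaces are finite dimensional \cite[\S4]{BH}, so the pairing is perfect.
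\end{proof}

\begin{proposition}\label{limit}
Let $B$ be a Bessel distribution of an irreducible representation $\pi$. There is a function $\Phi\in\mathcal C_\psi$ with the following property. For each $f\in C_c^\infty(G)$, and all $n$ large in terms of $f$,
$$B(f)=\int_Gf(g)\int_{U_n}\Phi(gu)\psi(u)^{-1}\,du\,dg.$$
\end{proposition}
\begin{proof}
By Lemma \ref{pairing}, we can write $\ell^\vee=b(v,\cdot)$. Put $\Phi(g)=\ell(\pi(g)v)$ and $v_n=\vol(U_n)e_nv$. The vectors $\pi(f)v_n$ are fixed by one open subgroup, so they lie in a finite dimensional space. For each $v^\vee$, the number $\langle\pi(f)v_n,v^\vee\rangle$ is eventually equal to $\langle\pi(f)\ell^\vee,v^\vee\rangle$. Hence $\pi(f)v_n=\pi(f)\ell^\vee$ for large $n$. Applying $\ell$ gives the formula.
\end{proof}

\section{Main theorem}\label{final}

We now assemble the results. The following statement contains Theorem \ref{intro}.

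\begin{theorem}\label{main}
Let $G$ be a connected reductive group over a non-Archimedean local field, with $P\neq G$, and let $\eps>0$.
\begin{enumerate}[label=(\Alph*)]
\item For every $\varphi\in C_c^\infty(G)$, we have $J(g,\varphi)\ll D(g)^{-1+\kappa/d-\eps}$ on $\Omega$. The function $J(\cdot,\varphi)$ is locally in $L^t$ on $G$, for $1\leq t<d/(d-\kappa)$.
\item Every Bessel distribution $B$ of an irreducible smooth representation $\pi$ is given on all of $G$ by integration against a locally constant function $j$ on $\Omega$. For each compact set $C\subset G$, there is a $\varphi\in C_c^\infty(G)$ such that $j=J(\cdot,\varphi)$ on $C\cap\Omega$.
\item If $B\neq0$, then $j$ determines the isomorphism class of $\pi$.
\item For a Chevalley group over $\mathbb Q_p$, the sums of \ref{split} satisfy
$$\Kl_p(m)\ll(1+L)^{N+r}p^{L(1-1/(2d))},$$
with a constant independent of $p$.
\end{enumerate}
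\end{theorem}
\begin{proof}
Part (A) follows from Proposition \ref{bound} and Lemma \ref{integrable}. Part (D) is Proposition \ref{uniform}.

For (B), we may assume that $C$ is compact and open. Take $\Phi$ from Proposition \ref{limit}, and then $\varphi$ from Proposition \ref{localise}. If $f$ is supported in $C$, then $B(f)=\int fJ_n(\cdot,\varphi)$ for large $n$. By Proposition \ref{bound}, we get
$$B(f)=\int_\Omega f(g)J(g,\varphi)\,dg.$$
The functions obtained from two choices of $C$ are locally constant on $\Omega$ and define the same distribution on the overlap. They therefore agree there, and glue to a function $j$.

For (C), the function $j$ determines $B$, by (B). The map $f\mapsto\pi(f)\ell^\vee$ is a $G$-equivariant surjection from $C_c^\infty(G)$ onto $\pi$. Its kernel consists of those $f$ for which $B(f'*f)=0$ for all $f'$. So $B$ determines $\pi$.
\end{proof}

\appendix
\section{Appendix: A limit on the exponent}

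\subsection{}
Let $G$ be split and semisimple of rank $r$, with $N$ positive roots. Let $R$ be the sum of the heights of the positive roots. We test $B$ against Howe's characters, which are the characters $\psi_\beta$ for regular nilpotent $\beta$; compare \cite{Ba4}.

\begin{proposition}
Let $\pi$ be irreducible, unitary and $\psi$-generic, and let $j\neq0$ be its Bessel function. If $t\geq1$ and $j$ is locally in $L^t$, then
$$t<\frac{2R+N+r}{2R-N}.$$
For ${\rm SL}_n$, this bound is $1+\frac{6(n+1)}{n(2n-1)}$.
\end{proposition}
\begin{proof}
Choose a pinning for which the $\chi_\alpha$ are the root coordinates, and let $K_n$ be the principal congruence subgroups of the resulting model over $\oo$. Put $a=(2\rho^\vee)(\varpi^n)$ and $H_n=a^{-1}K_na$. We may take $U_n=H_n\cap U$. Put $\bar P_n=H_n\cap\bar P$, so that $H_n=U_n\bar P_n$ and $\bar P_n\subset K_n$. Counting root coordinates gives
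$$\vol(U_n)\asymp q^{n(2R-N)},\qquad\vol(\bar P_n)\asymp q^{-n(2R+N+r)}.$$
The group $K_n/K_{2n}$ is abelian, and $\alpha(a)=\varpi^{2n}$ for $\alpha\in\Delta$. So $\psi|_{U_n}$ extends to a character $\psi_n$ of $H_n$ which is trivial on $\bar P_n$. Let $f_n=\vol(H_n)^{-1}\psi_n^{-1}{\bf 1}_{H_n}$.

Identify $\pi^\vee$ with the complex conjugate of $\pi$. By the uniqueness of Whittaker functionals, we may take $\ell^\vee=\bar\ell$. Then $B(f_n)$ is the squared norm of the restriction of $\ell$ to the image of the orthogonal projector $\pi(f_n)$. Fix $v$ with $\ell(v)=1$. For large $n$, we have $\pi(f_n)v=e_nv$ and $\ell(e_nv)=1$. By Lemma \ref{pairing}, we also have $\|e_nv\|^2=b(v,\bar v)/\vol(U_n)$ for large $n$. Hence $B(f_n)\gg\vol(U_n)$.

By Theorem \ref{main}, the average of $|j|$ over $H_n$ is at least $B(f_n)$. Since $|j|$ is left $U$-invariant, it has the same average over $C_n=U_1\bar P_n$. H\"older's inequality gives
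$$\int_{C_n}|j|^t\,dg\gg\vol(\bar P_n)\vol(U_n)^t\asymp q^{n\,(t(2R-N)-(2R+N+r))}.$$
The compact sets $C_n$ decrease and their measures tend to zero. So the left side tends to zero, and the exponent on the right must be negative. For ${\rm SL}_n$ we have $R=(n^3-n)/6$, $N=n(n-1)/2$ and $r=n-1$, which gives the stated value.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ba1} E.~M. Baruch, On Bessel distributions of ${\rm GL}_2$ over a $p$-adic field, \emph{J. Number Theory} 67 (1997).
\bibitem{Ba2} E.~M. Baruch, On Bessel distributions for quasi-split groups, \emph{Trans. Amer. Math. Soc.} 353 (2001).
\bibitem{Ba3} E.~M. Baruch, Bessel distributions for ${\rm GL}(3)$ over the $p$-adics, \emph{Pacific J. Math.} 217 (2004).
\bibitem{Ba4} E.~M. Baruch, Bessel functions for ${\rm GL}(n)$ over a $p$-adic field, in \emph{Automorphic representations, $L$-functions and applications: progress and prospects}, de Gruyter, 2005.
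\bibitem{BP} R. Beuzart-Plessis, A local trace formula for the Gan--Gross--Prasad conjecture for unitary groups: the Archimedean case, \emph{Ast\'erisque} 418 (2020).
\bibitem{BM} V. Blomer and S.~H. Man, Bounds for Kloosterman sums on ${\rm GL}(n)$, \emph{Math. Ann.} 390 (2024).
\bibitem{BS} C. Blondel and S. Stevens, Genericity of supercuspidal representations of $p$-adic ${\rm Sp}_4$, \emph{Compos. Math.} 145 (2009).
\bibitem{BH} C.~J. Bushnell and G. Henniart, Generalized Whittaker models and the Bernstein center, \emph{Amer. J. Math.} 125 (2003).
\bibitem{CCL} L. Cai, J. Chai and Y. Liu, Bessel distributions and Kloosterman sums, preprint.
\bibitem{Ca} W. Casselman, The unramified principal series of $p$-adic groups I. The spherical function, \emph{Compos. Math.} 40 (1980).
\bibitem{CS} W. Casselman and J. Shalika, The unramified principal series of $p$-adic groups II. The Whittaker function, \emph{Compos. Math.} 41 (1980).
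\bibitem{CST} J.~W. Cogdell, F. Shahidi and T.-L. Tsai, Local Langlands correspondence for ${\rm GL}_n$ and the exterior and symmetric square $\eps$-factors, \emph{Duke Math. J.} 166 (2017).
\bibitem{DR} R. D\k{a}browski and M. Reeder, Kloosterman sets in reductive groups, \emph{J. Number Theory} 73 (1998).
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem{JY} H. Jacquet and Y. Ye, Distinguished representations and quadratic base change for ${\rm GL}(3)$, \emph{Trans. Amer. Math. Soc.} 348 (1996).
\bibitem{LM1} E. Lapid and Z. Mao, Stability of certain oscillatory integrals, \emph{Int. Math. Res. Not.} (2013).
\bibitem{LM2} E. Lapid and Z. Mao, A conjecture on Whittaker--Fourier coefficients of cusp forms, \emph{J. Number Theory} 146 (2015).
\bibitem{Li} J. Linn, Bounds for Kloosterman sums for ${\rm GL}_n$, preprint.
\bibitem{Ma} S.~H. Man, Symplectic Kloosterman sums and Poincar\'e series, \emph{Ramanujan J.} 57 (2022).
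\bibitem{Mi} X. Miao, Bessel functions and Kloosterman integrals on ${\rm GL}(n)$, preprint, 2022.
\bibitem{Na} S. Nadimpalli, Generic cuspidal representations of $U(2,1)$, preprint, 2019.
\bibitem{SV} Y. Sakellaridis and A. Venkatesh, Periods and harmonic analysis on spherical varieties, \emph{Ast\'erisque} 396 (2017).
\bibitem{St} G. Stevens, Poincar\'e series on ${\rm GL}(r)$ and Kloostermann sums, \emph{Math. Ann.} 277 (1987).
\end{thebibliography}
\end{document}
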